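\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\Tr}{\operatorname{Tr}}\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dG}{\mathrm d\Gamma}\newcommand{\e}{\mathrm e}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\sch}[1]{[\![#1]\!]}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\sS}{\mathsf S}\newcommand{\sN}{\mathsf N}
\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}\newcommand{\cC}{\mathcal C}

\begin{document}
\title{Ferromagnetic order at positive temperature in a continuum electron gas via localized frames}
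\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider electrons in the plane in a uniform magnetic field. They have two valleys with anisotropic masses and interact through a weak, repulsive, valley-independent pair potential. We prove that near filling one and at low positive temperature the gas polarizes spontaneously in one valley. This is the Ising quantum Hall ferromagnet predicted by Abanin, Parameswaran, Kivelson and Sondhi. We treat the full Schr\"odinger operator, with no Landau level projection, ultraviolet cutoff or mean-field scaling. Localized frames provide the Ising variables, and strong subadditivity of the entropy replaces the spin flip in Peierls' argument.
\end{abstract}
\maketitle

\section{Introduction}

That repulsion and the Pauli principle can together produce a magnet is one of the oldest ideas in the quantum theory of solids. Few theorems support it. Ferromagnetic ground states are known for some Hubbard models, notably those with flat or nearly flat bands \cite{Mielke,Tasaki}. At positive temperature, order has been established for lattice fermions that are close to a classical system \cite{KL,BKU,DFF}. In the continuum we know of no proof of ferromagnetic order at positive temperature for mobile fermions whose repulsion does not depend on the internal degree of freedom.

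Even for classical particles, continuum phase transitions are known only in special models. These include the Widom--Rowlinson mixture \cite{Ruelle}, modified Kac interactions \cite{LMP,HJLP}, saturated interactions \cite{DRC} and specially constructed radial potentials \cite{OAI1}. The first of these results extends to quantum particles with Boltzmann statistics \cite{CP}. None of them relies on exchange. For interacting electrons in a magnetic field, recent progress concerns other questions: the dynamics \cite{BDN,DN}, Hartree--Fock theory \cite{CGMT}, and the Laughlin gap in the projected model \cite{OAI2}.

A natural candidate is the two-dimensional electron gas at filling one, where a flat Landau level lets exchange act unopposed \cite{SKKR}. With an ordinary spin the symmetry is continuous, and no order is expected at positive temperature. Abanin, Parameswaran, Kivelson and Sondhi \cite{APKS} observed that in semiconductors such as AlAs the role of spin is played by two valleys with different mass tensors, which leaves only a discrete symmetry to be broken. On the basis of Hartree--Fock theory and an effective field theory they predicted that the valley polarization survives at positive temperature; see also \cite{KPS}, and \cite{Shk,Feldman} for experiments.

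In this work we prove the prediction for weak, short-range potentials with positive Fourier transform. The usual routes are closed. We have no reflection positivity. A Landau level has no localized orthonormal basis \cite{Thouless}, so there is no classical lattice model to expand around. Finally, the symmetry that exchanges the valleys also rotates the plane, so it cannot be used to flip the interior of a contour.

Our starting point is the idea of Bachmann and De~Nittis \cite{BDN} that lattice arguments can be run in the continuum on an overcomplete \emph{localized frame} of magnetic coherent states. They use it for Lieb--Robinson bounds, and we apply it to equilibrium states. The occupation numbers of the coherent states are projections which almost commute at large distance, and they serve as Ising variables. Frame expansions show that a domain wall costs energy in proportion to its length. They also show that a state can be cut along a curve at an entropy cost of the same order.

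Instead of flipping a domain, we paste it into an equilibrium state of the same polarization, prepared with a small external field. The variational principle and an entropy inequality of Shearer's type \cite{CGFS} then bound its free energy from below, with the exact bulk term. This takes the place of the cluster expansion of Pirogov--Sinai theory \cite{Zah}, from which we borrow the contours and the idea of comparing phases up to surface errors. Contours are detected by an exponential weight, a device related to the localization methods of \cite{FL,YL}.

Section~\ref{sec:frames} collects the facts on frames and on the localization of states. The model and the main theorem are in Section~\ref{sec:main}. Section~\ref{sec:second} rewrites the Hamiltonian in frame variables and estimates the energy of a wall, and Section~\ref{sec:peierls} contains the Peierls argument. Four technical lemmas are proved in Section~\ref{sec:add}.

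\section{Localized frames in two valleys}\label{sec:frames}

\subsection{Landau levels}
We choose units in which a unit square carries one flux quantum, and let $D_j=-\mathrm i\partial_j-\mathbf A_j$ with $\mathbf A=\pi(-x_2,x_1)$. An electron has a valley index $\tau=\pm$. Fix $\alpha>1$. Let $D$ act in valley $\tau$ as $(\alpha^{\tau/2}D_1,\alpha^{-\tau/2}D_2)$, and set
\[
h=(D^2-2\pi)/4\pi .
\]
An area-preserving dilation turns each valley into the usual Landau problem, so $h$ has spectrum $\{0,1,2,\dots\}$. Let $\Pi=\Pi_+\oplus\Pi_-$ project onto $\ker h$, and let $Q=1-\Pi$. The coherent states $\chi_{\tau,x}=\Pi_\tau(\cdot,x)$ are normalized, and
\begin{equation}\label{overlap}
\Pi_\tau=\int|\chi_{\tau,x}\rangle\langle\chi_{\tau,x}|\,dx,\qquad
|\langle\chi_{\tau,x},\chi_{\tau,y}\rangle|^2=\e^{-\pi(\alpha^{-\tau}(x_1-y_1)^2+\alpha^{\tau}(x_2-y_2)^2)} .
\end{equation}

We work on the torus $\T=(\R/L\Z)^2$ with $L\in\mathbb N$. The one-particle space $\mathcal H$ consists of the $\mathbb C^2$-valued functions invariant under the magnetic translations by $Le_1$ and $Le_2$. Unit squares with integer corners are called \emph{cells} and denoted by $\square$. Distances are taken in the maximum norm.

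Kernels on $\T$ are sums over images. We keep the same symbols for them and normalize the $\chi_{\tau,x}$. Formulas taken from the plane then hold up to errors $O(\e^{-cL})$ per unit area. The total contribution of these errors vanishes as $L\to\infty$ and is absorbed by the other error terms, so we do not display them.

\subsection{Magnetic Gabor frames}
After the dilation, $\frac12\Z^2$ is a rectangular lattice with a quarter of a flux quantum per site. The following is therefore contained in \cite[Theorem 5.6 and Proposition 2.2]{BDN}. The decay estimate goes back to Jaffard \cite{Jaffard}.

\begin{prop}\label{prop:frame}
In the plane, $\mathfrak S=\sum_{\gamma\in\frac12\Z^2}|\chi_{\tau,\gamma}\rangle\langle\chi_{\tau,\gamma}|$ is bounded and boundedly invertible on $\operatorname{Ran}\Pi_\tau$. The numbers $a_{\gamma\gamma'}=\langle\chi_{\tau,\gamma},\mathfrak S^{-2}\chi_{\tau,\gamma'}\rangle$ satisfy $|a_{\gamma\gamma'}|\le C\e^{-c|\gamma-\gamma'|}$.
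\end{prop}

We write $\sch A=\Tr|A|^{1/2}$. This quantity is subadditive \cite{McC}, and $\sch{BAB'}\le(\|B\|\|B'\|)^{1/2}\sch A$.

\begin{cor}\label{cor:frame}
(i) If $f\in\operatorname{Ran}\Pi_\tau$ decays exponentially away from $x$, then $f=\sum_\gamma c_\gamma\chi_{\tau,x+\gamma}$ with $|c_\gamma|\le C\e^{-c|\gamma|}$.

(ii) $\sch{1_\square\Pi1_{\square'}}\le C\e^{-c\dist(\square,\square')}$, in the plane and on $\T$.
\end{cor}
\begin{proof}
We have $\Pi_\tau=\mathfrak S\,\mathfrak S^{-2}\mathfrak S=\sum a_{\gamma\gamma'}|\chi_{\tau,\gamma}\rangle\langle\chi_{\tau,\gamma'}|$. Together with a magnetic translation this gives (i). For (ii), apply subadditivity to this sum of rank-one operators, and then to the sum over images.
\end{proof}

\subsection{Localization of states}
Let $\rho$ be an even state on the fermionic Fock space over a Hilbert space, and let $X$ be a contraction from that space to another one. Second-quantize the isometry $f\mapsto Xf\oplus(1-X^*X)^{1/2}f$ and trace out the second summand. This defines the localized state $\rho_X$ \cite{HLS,Lewin}. Normal-ordered expectations in $\rho_X$ are obtained from those in $\rho$ by the substitution $a(f)\mapsto a(X^*f)$. The entropy $S(\rho_X)$ depends only on $A=X^*X$, and we denote it by $\sS_\rho(A)$. All our states have finite kinetic energy, so these entropies are finite.

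Fix smooth functions $j_\square$, translates of each other, which are supported within distance $1/2$ of $\square$ and satisfy $\sum j_\square^2=1$.

\begin{lemma}\label{lem:entropy}
Let $0\le A,A'\le1$.

(i) If $A+A'\le1$, then $\sS_\rho(A+A')\le\sS_\rho(A)+\sS_\rho(A')$.

(ii) $|\sS_\rho(A)-\sS_\rho(A')|\le C\sch{A-A'}$.

(iii) If $\rho$ is invariant under the magnetic translations by $\Z^2$ and $U$ is a union of cells, then $\sS_\rho(\sum_{\square\subset U}j_\square^2)\ge|U|L^{-2}S(\rho)$.
\end{lemma}

The proof is in Section~\ref{sec:add}.

\section{Ferromagnetic order at positive temperature}\label{sec:main}

\subsection{The interacting Hamiltonian}
\begin{assumption}\label{ass}
The pair potential is $w=g*g$, where $g$ is real and invariant under rotation by $\pi/2$, $\e^{c|x|}g\in L^2(\R^2)$ for some $c>0$, and $\hat g$ has no zeros.
\end{assumption}

In particular $\hat w>0$ and $|w(x)|\le C\e^{-c|x|}$.

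\begin{ex}
The repulsions $\e^{-(x_1^2+x_2^2)/a^2}$ and $\e^{-\sqrt{x_1^2+x_2^2}/a}$ satisfy the assumption for every range $a>0$. \hfill$\blacktriangleleft$
\end{ex}

Let $N_\pm$ be the numbers of electrons in the two valleys, $N=N_++N_-$ and $M=N_+-N_-$. With $w$ periodized, the Hamiltonian on the Fock space over $\mathcal H$ is
\begin{equation}\label{H}
H_z=\dG(h)+\lambda\sum_{i<j}w(x_i-x_j)-\mu N-zM .
\end{equation}
The coupling $\lambda>0$ measures the interaction in units of the cyclotron energy. Since $\hat w\ge0$, the interaction is bounded below by $-CN$, and the Gibbs state exists at every temperature $T>0$. A rotation by $\pi/2$ combined with the exchange of the valleys maps $H_z$ to $H_{-z}$ and $M$ to $-M$. We set
\[
\bar\mu=\int w(x)\Big(1-\tfrac12|\Pi_\tau(0,x)|^2\Big)dx ,
\]
which does not depend on $\tau$.

\subsection{Long-range order}
\begin{thm}\label{thm:main}
Let $\alpha>1$ and let $w$ satisfy Assumption~\ref{ass}. There are $\xi_0,C>0$, and for each $\varepsilon\in(0,\frac12)$ there is $\lambda_0>0$, with the following property. If
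\[
0<\lambda\le\lambda_0,\qquad 0<T\le\lambda^2,\qquad \mu=\lambda(\bar\mu+\xi),\quad|\xi|\le\xi_0,
\]
then for all sufficiently large $L$ the Gibbs state of $H_0$ satisfies $|\av N/L^2-1|\le C\lambda$ and
\[
\mathbb P\Big(\big|\,|M|/L^2-1\,\big|>\varepsilon\Big)\le\varepsilon .
\]
\end{thm}

Thus, with high probability, almost all electrons sit in the same valley. Griffiths' argument \cite{Griffiths} turns this into a statement on the thermodynamic functions.

\begin{cor}\label{cor:main}
Under the same hypotheses, the Gibbs state of $H_z$ satisfies, for every $z>0$,
\[
\frac{\av M_z}{L^2}=-\frac{\av M_{-z}}{L^2}\ge1-\varepsilon-\frac{T\log4}{zL^2}.
\]
Hence the spontaneous magnetization is at least $1-\varepsilon$, and no limit of the free energy per unit area is differentiable at $z=0$.
\end{cor}
\begin{proof}
By symmetry, $M\ge(1-\varepsilon)L^2$ has probability at least $1/4$ at $z=0$. Since $M$ commutes with $H_0$, convexity gives $z\av M_z\ge T\log\av{\e^{zM/T}}_0\ge z(1-\varepsilon)L^2-T\log4$.
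\end{proof}

\begin{rem}
The anisotropy may be arbitrarily small, but $\alpha=1$ is excluded, as the Mermin--Wagner theorem suggests it must be. The critical temperature is expected to be of order $\lambda$, which we do not reach. Nor do we treat the unscreened Coulomb potential. \hfill$\blacktriangleleft$
\end{rem}

From now on $C,c>0$ depend only on $\alpha$ and $g$, and $\lambda,T,\mu$ are as in the theorem.

\section{Second quantization on the frame}\label{sec:second}

\subsection{Local energies}
All states below commute with $N_\pm$ and have finite kinetic energy $K=\av{\dG(h)}$. We write $\|A\|_\rho^2=\av{A^*A}$. We split the field as $\psi=p+u$, where $p_\tau(x)=a(\chi_{\tau,x})$ is bounded and $u=Q\psi$. A sum over omitted valley indices is understood in all squared norms. Define
\[
q(x)=\|u(x)\|_\rho^2,\qquad k(x)=\|Du(x)\|_\rho^2+q(x),\qquad \mathfrak t(x)=\tfrac1{4\pi}\big(\|Du(x)\|_\rho^2-2\pi q(x)\big).
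\]
Then $K=\int\mathfrak t\ge\int q$. We put $k_\square=\int_\square k$ and $\phi(y)=\sqrt y+y$.

\begin{lemma}\label{lem:kin}
(i) $\int_\square q\le C\sqrt{k_\square}$ and $\iint_{\square\times\square'}\|u(x)u(y)\|_\rho^2\le C(k_\square+k_{\square'})$.

(ii) We have $\int_\square\big|\|\psi_\tau\|_\rho^2-\|p_\tau\|_\rho^2\big|\le C\phi(k_\square)$ and
\[
\iint_{\square\times\square'}\Big|\|\psi_\tau(x)\psi_{\tau'}(y)\|_\rho^2-\|p_\tau(x)p_{\tau'}(y)\|_\rho^2\Big|\le C\phi(k_\square+k_{\square'}).
\]

(iii) There is $c_0>0$ such that $\int\zeta^2\mathfrak t\ge\frac1{16\pi}\int\zeta^2k$ whenever $\zeta>0$ and $|\nabla\log\zeta|\le c_0$.
\end{lemma}

The proof is in Section~\ref{sec:add}. The Ising variables are the projections $n_\tau(x)=p_\tau^*(x)p_\tau(x)$. From them we form the excess charge, the spin, and the density of defects relative to the phase $\sigma=\pm$:
\[
E=n_++n_--1,\qquad \Sigma=n_+-n_-,\qquad d_\sigma=\av{1-\sigma\Sigma}.
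\]
Since $n_+(x)$ and $n_-(x)$ commute, we have $\Sigma^2=1-E^2$ and $\pm E\le E^2\le1-\sigma\Sigma$.

Let $v(x)=\frac12\int w(x-y)\|\psi(x)\psi(y)\|^2_\rho\,dy$, and define $v_\Pi$ in the same way with $p$ in place of $\psi$. We use the standard rewriting of the projected interaction as a square. The anticommutation relations give
\begin{equation}\label{normal}
n_\tau(x)n_{\tau'}(y)=p^*_\tau(x)p^*_{\tau'}(y)p_{\tau'}(y)p_\tau(x)+\delta_{\tau\tau'}\Pi_\tau(x,y)p_\tau^*(x)p_\tau(y).
\end{equation}
The kernel $w(x-y)\Pi_\tau(x,y)$ commutes with the magnetic translations, which act irreducibly on $\operatorname{Ran}\Pi_\tau$. Its compression to that space is therefore the scalar $\int w(x)|\Pi_\tau(0,x)|^2dx$. Hence
\[
\int v_\Pi-\bar\mu\av{\dG(\Pi)}=\tfrac12\int\|g*E\|_\rho^2+\text{const}.
\]
After adding a constant to $H_z$, we obtain
\begin{equation}\label{Hframe}
\av{H_z}=K+\int\big(\lambda\epsilon+\lambda\mathfrak r-z\mathfrak m\big),
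\end{equation}
where, with $q_\tau=\|u_\tau\|_\rho^2$,
\[
\epsilon=\tfrac12\|g*E\|_\rho^2-\xi\av E,\qquad \mathfrak r=v-v_\Pi-(\bar\mu+\xi)q,\qquad \mathfrak m=\av\Sigma+q_+-q_- .
\]
For either sign $\sigma$, the Cauchy--Schwarz inequality and Lemma~\ref{lem:kin} give
\begin{equation}\label{local}
\|g*E\|_\rho^2+|\epsilon|\le C\big(|g|*d_\sigma+d_\sigma\big),\qquad |\sigma\mathfrak m-1+d_\sigma|\le q,\qquad\int_\square|\mathfrak r|\le C\phi(\tilde k_\square),
\end{equation}
where $\tilde k_\square=\sum_{\square'}\e^{-c\dist(\square,\square')}k_{\square'}$.

\subsection{The Peierls condition}
For $x\ne y$, let $O_\tau(x,y)$ be the projection onto the states with exactly one electron in the span of $\chi_{\tau,x}$ and $\chi_{\tau,y}$. The second quantization of a traceless operator on this span vanishes on the range of $1-O_\tau(x,y)$. In particular,
\begin{equation}\label{odd}
\big(n_\tau(x)-n_\tau(y)\big)^2=\mathsf s_\tau\,O_\tau(x,y),\qquad \mathsf s_\tau=1-|\langle\chi_{\tau,x},\chi_{\tau,y}\rangle|^2 .
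\end{equation}
We call $(x,y)$ a \emph{step} if $x-y$ is parallel to an axis and $\frac12\le|x-y|\le1$. The next lemma is the only place where $\alpha\neq1$ is used.

\begin{lemma}\label{lem:step}
For every step, $\|O_\tau(x,y)\|_\rho\le C\big(\|E(x)\|_\rho+\|E(y)\|_\rho\big)$.
\end{lemma}
\begin{proof}
The operators $\delta_\tau=n_\tau(x)-n_\tau(y)$ commute, so by \eqref{odd}
\[
\mathsf s_+O_+-\mathsf s_-O_-=(\delta_+-\delta_-)\big(E(x)-E(y)\big).
\]
By \eqref{overlap}, the numbers $\mathsf s_+$, $\mathsf s_-$ and $|\mathsf s_+-\mathsf s_-|$ are bounded below. Since $O_\pm$ are commuting projections, the square of the left side dominates $cO_\tau$.
\end{proof}

The energy controls only the smeared charge $g*E$. The frame allows us to remove the smearing.

\begin{prop}\label{prop:deconv}
There is $c_1>0$ such that $\frac12\int W\|g*E\|_\rho^2\ge c_1\int W\av{E^2}$ for every weight $W>0$ satisfying $W(x)\le(1+|x-y|)^{20}W(y)$.
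\end{prop}
\begin{proof}
Fix a valley and omit its index. We have $\partial_in(x)=a^*(f)a(\chi_x)+a^*(\chi_x)a(f)$, where $f$ is the component of $\partial_{x_i}\chi_x$ orthogonal to $\chi_x$. It is a magnetic translate of a fixed vector with Gaussian decay. By Corollary~\ref{cor:frame}(i), $f=\sum_{\gamma\neq0}c_\gamma\chi^\perp_{x+\gamma}$, where $\perp$ denotes the component orthogonal to $\chi_x$. Each term contributes to $\partial_in(x)$ a traceless operator on the span of $\chi_x$ and $\chi_{x+\gamma}$. By \eqref{odd},
\[
\|\partial_in(x)\|_\rho\le C\sum_\gamma|c_\gamma|\,\|n(x)-n(x+\gamma)\|_\rho .
\]
Join $x$ to $x+\gamma$ by steps of length $\frac12$ and apply Lemma~\ref{lem:step}. This yields
\begin{equation}\label{bernstein}
\|\nabla E(x)\|_\rho\le C\sum_{\gamma\in\frac12\Z^2}\e^{-c|\gamma|}\|E(x+\gamma)\|_\rho .
\end{equation}
Let $\tn F^2=\int W\|F\|_\rho^2$. A translation by $y$ increases this norm by at most the factor $(1+|y|)^{10}$, so $\tn{\nabla E}\le C\tn E$. Take $\jmath$ with $\int\jmath=1$ and $\hat\jmath\in C_c^\infty$, and let $\jmath_R=R^2\jmath(R\,\cdot)$. For a sufficiently large fixed $R$,
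\[
\tn{E-\jmath_R*E}\le CR^{-1}\tn{\nabla E}\le\tfrac12\tn E .
\]
Since $\hat g$ is smooth and has no zeros, $\jmath_R$ is the convolution of $g$ with a Schwartz function. Hence $\tn{\jmath_R*E}\le C\tn{g*E}$.
\end{proof}

We fix $\xi_0=c_1/2$. Let $F_z(\rho)=\av{H_z}-TS(\rho)$. The Gibbs state minimizes this functional.

\begin{lemma}\label{lem:apriori}
For $0\le z\le\frac14$ and small $\lambda$, we have $\min F_z\le-zL^2$, and every state satisfies
\[
\tfrac12K+c\lambda\int\av{E^2}+z\int d_+\le F_z(\rho)-\min F_z+C\lambda^2L^2 .
\]
\end{lemma}
\begin{proof}
The Slater determinant filling $\operatorname{Ran}\Pi_+$ has $F_z=-zL^2$. For a general state we use \eqref{Hframe} and four bounds. Proposition~\ref{prop:deconv} gives $\int\epsilon\ge\frac{c_1}2\int\av{E^2}$. By \eqref{local} and Lemma~\ref{lem:kin}(iii), $\int|\mathfrak r|\le C(L\sqrt K+K)$ and $\int\mathfrak m\le L^2-\int d_++K$. Finally, $S(\rho)\le K+\Tr\e^{-h}\le K+CL^2$.
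\end{proof}

For the Gibbs state at $z=0$ this gives $|\av N-L^2|\le\int\av{E^2}+K\le C\lambda L^2$, which is the first claim of Theorem~\ref{thm:main}.

\subsection{Block spins}
The $n_\tau(x)$ do not commute, so we define contours through the positions of the electrons. Let $\ell\geq2$ be such that $L/\ell$ is an integer. For each \emph{node} $b\in\ell\Z^2$ let $\varphi_b(x)=\prod_i(1-|x_i-b_i|/\ell)_+$. Then $\sum_b\varphi_b=1$ and $\int\varphi_b=\ell^2$. We define the multiplication operators
\[
\nu_{b,\tau}=\ell^{-2}\sum_{j:\,\tau_j=\tau}\varphi_b(x_j),\qquad \hat s_b=\nu_{b,+}-\nu_{b,-},\qquad s_b=\min\{\nu_{b,+},1\}-\min\{\nu_{b,-},1\}.
\]
Let $I_b=\{|x-b|\le3\ell\}$, $\mathsf k_b=\ell^{-2}\sum_{\square\cap I_b\neq\emptyset}k_\square$ and $\mathsf e_b=\phi(\mathsf k_b)+\ell^{-1}$.

\begin{lemma}\label{lem:overfill}
If $|b-b'|\le\ell$, then $\|s_{b'}-\hat s_{b'}\|_\rho\le C(\sqrt{\mathsf k_b}+\ell^{-1})$.
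\end{lemma}

The proof is in Section~\ref{sec:add}.

\begin{prop}\label{prop:block}
For neighbouring nodes $b,b'$ and every $r\ge1$,
\begin{align}
\ell^{-2}\int\varphi_b\,d_\sigma&\le\av{1-\sigma s_b}+C\mathsf e_b,\label{block1}\\
\av{1-s_bs_{b'}}&\le\frac{Cr}\ell\int_{I_b}\av{E^2}+C\e^{-cr^2}+C\mathsf e_b .\label{block2}
\end{align}
\end{prop}
\begin{proof}
Lemmas~\ref{lem:kin}(ii) and \ref{lem:overfill} give \eqref{block1}. Together with \eqref{normal} they also give
\begin{equation}\label{pairs}
\av{1-s_bs_{b'}}\le\ell^{-4}\iint\varphi_b(x)\varphi_{b'}(y)\big(1-\operatorname{Re}\av{\Sigma(x)\Sigma(y)}\big)\,dx\,dy+C\mathsf e_b .
\end{equation}
Pairs with $\min_i|x_i-y_i|<\frac12$ contribute at most $C/\ell$. For any other pair, go from $x$ to $y$ first horizontally and then vertically, through steps $(x^i,x^{i+1})$ with $0\le i<J\le C\ell$. Choose the path so that $x^i-x$ depends only on $y-x$. Put $j=\min\{J,\lceil r\rceil\}$. Then
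\[
1-\operatorname{Re}\av{\Sigma(x)\Sigma(x^j)}=\tfrac12\|\Sigma(x)-\Sigma(x^j)\|_\rho^2+\tfrac12\av{E(x)^2+E(x^j)^2}\le Cr\sum_{i\le j}\av{E(x^i)^2},
\]
by \eqref{odd} and Lemma~\ref{lem:step}. For $i\ge j$, write $O=O_\tau(x^i,x^{i+1})$ and $\delta=n_\tau(x^i)-n_\tau(x^{i+1})=O\delta O$. We have $O=\mathsf n(2-\mathsf n)$, where $\mathsf n$ counts the electrons in the span of the two coherent states. Since $|x-x^i|\ge i/4$, it follows from \eqref{overlap} that $\|[O,\Sigma(x)]\|\le C\e^{-ci^2}$. Therefore
\[
|\av{\Sigma(x)\delta}|\le\|O\Sigma(x)\|_\rho\|O\|_\rho\le\|O\|_\rho^2+C\e^{-ci^2}.
\]
Summing over the steps, we find
\[
1-\operatorname{Re}\av{\Sigma(x)\Sigma(y)}\le Cr\sum_{i\le J}\av{E(x^i)^2}+C\e^{-cr^2}.
\]
Insert this in \eqref{pairs} and integrate first over $x$ at fixed $y-x$. There are at most $C\ell$ points on the path and $y-x$ ranges over an area $C\ell^2$, which gives \eqref{block2}.
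\end{proof}

\section{A Peierls argument without spin flip}\label{sec:peierls}

We first choose a large integer $m$, then a small $\lambda$, and then a large $L$. Constants $C_m$ may depend on $m$. We set
\[
r=m^{1/8},\qquad\delta=m^{-3/2},\qquad\ell\in[\lambda^{-1/2},2\lambda^{-1/2}]\ \text{ with }\ L/m\ell\in\mathbb N .
\]

\subsection{Contours}
Divide $\T$ into $\sN=(L/m\ell)^2$ half-open squares of side $m\ell$, called \emph{plaquettes}. Each contains $m^2$ nodes. Two plaquettes are adjacent if their closures meet. Let $B^*$ be the closed square formed by $B$ and its eight neighbours, and let
\[
\mathsf d_B^\sigma=\sum_{b\in B^*}(1-\sigma s_b).
\]
Given a configuration of the electrons, label $B$ by $\sigma$ if $\mathsf d_B^\sigma\le\frac14$, and by $0$ if this holds for neither sign. The labelling is \emph{admissible}, meaning that $+$ and $-$ are never adjacent. For an admissible labelling, $\Gamma$ denotes the set of plaquettes labelled $0$ and $|\Gamma|$ their number. The connected components of $\Gamma$ are the \emph{contours}, and $\partial\Gamma$ is the set of the other plaquettes adjacent to $\Gamma$.

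Small rare contours carry too much positional entropy, and we erase them.

\begin{lemma}\label{lem:skeleton}
To every admissible labelling one can assign an admissible labelling $\eta$, its \emph{skeleton}, with the following properties.

(i) The two labellings differ on at most $\sN/m^2$ plaquettes, and they agree on the set $\Gamma\cup\partial\Gamma$ of the skeleton.

(ii) For each $n\geq1$, at most $(Cm^2)^n$ skeletons have $|\Gamma|=n$.
\end{lemma}

The proof is in Section~\ref{sec:add}. The bound in (ii) does not depend on the volume.

\subsection{Cutting and pasting}
We need one reference state for each phase. In the Gibbs state of $H_z$, the magnetization $\av M_z$ vanishes at $z=0$. By Lemma~\ref{lem:apriori} it exceeds $(1-\delta)L^2$ at $z=C\lambda^2/\delta$. Hence $\av M_\Delta=(1-\delta)L^2$ for some $0<\Delta\le C_m\lambda^2$. Let $\rho_\sigma$ be the Gibbs state at $z=\sigma\Delta$. It is invariant under the magnetic translations by $\Z^2$. By Lemma~\ref{lem:apriori} and \eqref{local}, it satisfies
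\begin{equation}\label{ref}
k_\square\le C\lambda^2,\qquad\int_\square d_\sigma\le2\delta .
\end{equation}
Put $f_z=L^{-2}\min F_z$. Using $\rho_+$ as a trial state at $z=0$, we get
\begin{equation}\label{tangent}
f_\Delta=f_{-\Delta}\ge f_0-\Delta(1-\delta).
\end{equation}

Fix a skeleton with $\Gamma\neq\emptyset$. Let $\Lambda_\sigma$ be the union of its plaquettes labelled $\sigma$, and let $\varrho(x)=\dist(x,\Gamma)$. Given $t\in[\frac54m\ell,\frac74m\ell]$, let $U_\sigma$ be the union of the cells whose centre lies in $\Lambda_\sigma$ and has $\varrho>t$. The wall zone and the strips along the cuts are
\[
Z=\T\setminus(U_+\cup U_-),\qquad Y_\sigma=\{x:\dist(x,\partial U_\sigma)\le3r\}.
\]
For a state $\rho$ we set
\[
\omega=\min\{1,\e^{-(\varrho-3m\ell)/\ell_0}\},\qquad\cK=\int\omega k,\qquad \cC=\sum_\sigma\int_{Y_\sigma}d_\sigma+m^{-3/8}\ell|\Gamma| .
\]
Here $\ell_0$ is a large constant depending only on $\alpha$ and $g$. Since $\partial U_\sigma\subset\{|\varrho-t|\le1\}$, we have, for $j\geq1$,
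\begin{equation}\label{geom}
|\{\dist(\cdot,\partial U_\sigma)\le j\}|\le Cj(m\ell+j)|\Gamma|,\qquad\int\omega^{1/2}\le Cm^2\ell^2|\Gamma| .
\end{equation}
A quantity is called \emph{negligible}, and denoted by $\cN$, if its modulus is at most
\[
C_m\lambda^{1/4}\big(\cK+\lambda\ell|\Gamma|\big).
\]
Write $\omega_\square=\sup_\square\omega$. By \eqref{geom} and the Cauchy--Schwarz inequality, the following are negligible:
\begin{equation}\label{negl}
C_m\lambda^2\big(\cK+\ell^2|\Gamma|\big),\qquad\lambda\sum_\square\omega_\square\,\phi(\tilde k_\square+\lambda^2),\qquad\lambda\ell\sum_{b:\,\varrho(b)\le2m\ell}\mathsf e_b .
\end{equation}

\begin{prop}\label{prop:cut}
If $\rho$ satisfies $K+\sum_\sigma\int_{U_\sigma}d_\sigma\le\delta L^2$, then
\[
F_0(\rho)-\min F_0\ge c\cK+c\lambda\int_Z\av{E^2}-C\lambda\cC-\cN .
\]
\end{prop}
\begin{proof}
Let $\theta_\sigma=(1-\omega)1_{U_\sigma}$, which is Lipschitz with $|\nabla\theta_\sigma|\le\omega/\ell_0$. The free energy of the domain $U_\sigma$ is defined as
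\[
\mathcal F_\sigma=K_\sigma+\lambda\int_{U_\sigma}(\epsilon+\mathfrak r)-T\sS_\rho(\theta_\sigma^2),\qquad K_\sigma=\frac1{4\pi}\int\big(\|D\theta_\sigma u\|_\rho^2-2\pi\theta_\sigma^2q\big).
\]
Steps 1 to 4 prove that
\begin{equation}\label{domain}
\mathcal F_\sigma-\Delta\int_{U_\sigma}\sigma\mathfrak m\ge|U_\sigma|f_\Delta-C\lambda\cC-\cN .
\end{equation}
We may assume that $U=U_\sigma$ is not empty. We write $\theta=\theta_\sigma$, $Y=Y_\sigma$ and $\varrho_U=\dist(\cdot,\partial U)$.

\smallskip\noindent\emph{Step 1: the pasted state.} Let $\mathsf T=\Pi1_U\Pi$. Let $P_1$ be its spectral projection on $(\frac12,1]$, and let $P_2=\Pi-P_1$. Let $\vartheta=(\sum_{\square\subset U^c}j_\square^2)^{1/2}$, so that $\theta\vartheta=0$. Define
\[
X=(X_1,X_2):\mathcal H\oplus\mathcal H\to\mathcal H,\qquad X_1=P_1+Q\theta Q,\qquad X_2=P_2+Q\vartheta Q .
\]
Then $XX^*\le1$, and we set $\rho'=(\rho\otimes\rho_\sigma)_X$. The indices $1$, $2$ and the prime refer to $\rho$, $\rho_\sigma$ and $\rho'$. We call $U$ side $1$ and $U^c$ side $2$. The fields of $\rho'$ are
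\[
p'_\tau(x)=a_1(P_1\chi_{\tau,x})+a_2(P_2\chi_{\tau,x}),\qquad u'=Q(\theta u_1+\vartheta u_2).
\]
Since $X^*$ is isometric on $\operatorname{Ran}\Pi$, the $p'$ obey the same anticommutation relations as the $p$. From $P_1\le2\mathsf T$ and $P_2\le2(\Pi-\mathsf T)$ we obtain
\begin{equation}\label{tail}
\|p'_\tau(x)-p_{j,\tau}(x)\|\le C\|(\Pi-P_j)\chi_{\tau,x}\|\le C\e^{-c\varrho_U(x)}\qquad\text{for $x$ on side $j$}.
\end{equation}
Since $h=QhQ$, it follows from \eqref{ref} and \eqref{geom} that
\begin{equation}\label{kinetic}
K'\le K_\sigma+\int_{U^c}\mathfrak t_2+\cN .
\end{equation}

\smallskip\noindent\emph{Step 2: the lowest levels.} Let $\gamma$ be the one-particle density matrix of a state. Then $d_\sigma$ is the density of the operator $\mathfrak d=(\Pi_\sigma-\Pi_\sigma\gamma\Pi_\sigma)\oplus\Pi_{-\sigma}\gamma\Pi_{-\sigma}$, and $0\le\mathfrak d\le1$. For the pasted state, $\mathfrak d'=P_1\mathfrak d_1P_1+P_2\mathfrak d_2P_2$. With $Y'=\{\varrho_U\le2r\}$ and Hilbert--Schmidt norms,
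\[
\|\mathfrak d_j^{1/2}P_j1_{Y'}\|_2^2\le2\int_Yd_{\sigma,j}+2\|1_{Y^c}P_j1_{Y'}\|_2^2 .
\]
By \eqref{tail}, $P_j\chi_{\tau,y}$ is within $C\e^{-c\varrho_U(y)}$ of either $\chi_{\tau,y}$ or $0$. Integrating over $y\in Y^c$, we see that the last term is at most $C\e^{-cr}m\ell|\Gamma|$. By \eqref{ref} and \eqref{geom},
\[
\int_Yd_{\sigma,2}\le C\delta rm\ell|\Gamma|=Cm^{-3/8}\ell|\Gamma| .
\]
Thus all three states satisfy $\int_{Y'}d_\sigma\le C\cC$. By \eqref{local}, all three also satisfy
\begin{equation}\label{near}
\int_{\varrho_U\le r}\big(\|g*E\|^2+|\epsilon|\big)\le C\cC .
\end{equation}
On side $j$, \eqref{tail} and the decay of $g$ give $|\epsilon'-\epsilon_j|\le C\e^{-c\varrho_U}$. We use this bound where $\varrho_U>r$, and conclude that
\begin{equation}\label{low}
\int\epsilon'\le\int_U\epsilon_1+\int_{U^c}\epsilon_2+C\cC .
\end{equation}

\smallskip\noindent\emph{Step 3: the higher levels.} Fix a cell $\square$ on side $j$. Then $u'-u_j=Q(\mathsf f_1u_1+\mathsf f_2u_2)$, where $(\mathsf f_1,\mathsf f_2)$ is $(\theta-1,\vartheta)$ for $j=1$ and $(\theta,\vartheta-1)$ for $j=2$. Recall that $\omega=1$ near $\partial U$ and that $\log\omega$ is $\ell_0^{-1}$-Lipschitz. With \eqref{tail}, this gives for all $y$
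\begin{equation}\label{diff}
|\mathsf f_1(y)|+|\mathsf f_2(y)|+\|p'(y)-p_j(y)\|\le C\omega_\square\,\e^{\dist(y,\square)/\ell_0}.
\end{equation}
The integrand of $v-v_\Pi$ is a sum of products of four fields $p$ or $u$, at least one of which is $u$. Replace the primed fields one at a time by those with index $j$. Each resulting term contains one difference, $p'-p_j$ or $u'-u_j$. It also contains at least one field of the form $Q(\mathsf f_1u_1+\mathsf f_2u_2)$ with bounded coefficients.

The fields of type $p$ are bounded operators. For the others, the Gaussian decay of $\Pi$ gives, for any vector-valued function $F$,
\[
\|QF\|^2_{L^2(\square')}\le C\sum_{\square''}\e^{-2\dist(\square',\square'')}\|F\|^2_{L^2(\square'')},
\]
and this can be applied in each variable. By Lemma~\ref{lem:kin}(i) and \eqref{ref}, one such field, or a product of two, has a squared $L^2$ norm bounded by a local average of $C(k+\lambda^2)$. The difference supplies the factor \eqref{diff}, whose growth is beaten by the decay of $w$ and $\Pi$ when $\ell_0$ is large. The Cauchy--Schwarz inequality now yields
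\[
\int_\square|\mathfrak r'-\mathfrak r_j|\le C\omega_\square\,\phi(\tilde k_\square+\lambda^2),\qquad\int_\square|\mathfrak m'-\mathfrak m_j|\le C\omega_\square(1+\tilde k_\square),
\]
where $\tilde k$ refers to $\rho$. After multiplication by $\lambda$ and $\Delta$ respectively, the sums over $\square$ are negligible by \eqref{negl}.

\smallskip\noindent\emph{Step 4: the entropy.} Write $\theta=1_U+\mathsf g$, with $|\mathsf g|\le\omega$. Then
\[
X_1-\theta=(P_1-\mathsf T)-\Pi1_UQ-Q1_U\Pi-\Pi\mathsf g-Q\mathsf g\Pi .
\]
Moreover, $|P_1-\mathsf T|\le2\mathsf T(\Pi-\mathsf T)=2\Pi1_UQ1_U\Pi$ and $Q1_U\Pi=Q(1_U\Pi1_{U^c}-1_{U^c}\Pi1_U)$. Corollary~\ref{cor:frame}(ii) and \eqref{geom} give $\sch{X_1-\theta}\le Cm^2\ell^2|\Gamma|$. The same bound holds for $X_2-\vartheta$. Since $\theta\vartheta=0$, it also holds for $X^*X-\theta^2\oplus\vartheta^2$. By Lemma~\ref{lem:entropy}(ii) and (iii),
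\[
S(\rho')\ge\sS_\rho(\theta^2)+|U^c|L^{-2}S(\rho_\sigma)-Cm^2\ell^2|\Gamma| .
\]
The last term is negligible after multiplication by $T$. Combine this with \eqref{kinetic}, \eqref{low}, Step 3 and the translation invariance of $\rho_\sigma$. The result is
\[
L^2f_\Delta\le F_{\sigma\Delta}(\rho')\le\mathcal F_\sigma-\Delta\int_U\sigma\mathfrak m+|U^c|f_\Delta+C\lambda\cC+\cN,
\]
which is \eqref{domain}.

\smallskip\noindent\emph{Step 5: the wall.} From \eqref{domain}, \eqref{tangent} and \eqref{local},
\[
\mathcal F_++\mathcal F_-\ge(L^2-|Z|)f_0+\Delta\Big(\delta L^2-\delta|Z|-K-\sum_\sigma\int_{U_\sigma}d_\sigma\Big)-C\lambda\cC-\cN .
\]
We have $f_0\le0$, and $\Delta|Z|$ is negligible. By the hypothesis, the right side is therefore at least $L^2f_0-C\lambda\cC-\cN$.

Let $\zeta^2=1-\theta_+^2-\theta_-^2=\omega(2-\omega)$. By Lemma~\ref{lem:entropy}(i),
\[
F_0(\rho)-\mathcal F_+-\mathcal F_-\ge(K-K_+-K_-)+\lambda\int_Z(\epsilon+\mathfrak r)-T\sS_\rho(\zeta^2).
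\]
We estimate the terms in turn. Since $|\nabla\log\zeta|\le1/\ell_0$, Lemma~\ref{lem:kin}(iii) gives, for large $\ell_0$,
\[
K-K_+-K_-\ge\int\zeta^2\mathfrak t-C\ell_0^{-1}\cK\ge c\cK .
\]
The term $\lambda\int_Z\mathfrak r$ is negligible by \eqref{local} and \eqref{negl}.

Next, apply Proposition~\ref{prop:deconv} with $W=(1+\dist(\cdot,Z))^{-20}$. By \eqref{near} and \eqref{geom},
\[
\int_{Z^c}W\|g*E\|_\rho^2\le C\cC+Cr^{-18}m\ell|\Gamma|\le C\cC .
\]
Hence $\int_Z\epsilon\ge(c_1-\xi_0)\int_Z\av{E^2}-C\cC$.

Finally, use the Gibbs variational principle for the one-body operator $\mathfrak h=D^2-\log\omega$. It gives $\sS_\rho(\zeta^2)\le\Tr(\mathfrak h\,\zeta\gamma\zeta)+\Tr\e^{-\mathfrak h}$. The second trace is at most $C\int\omega$ by the Golden--Thompson inequality. The operators $p(x)$ and $Dp(x)$ are bounded, so Lemma~\ref{lem:kin}(i) bounds the first trace by
\[
C\sum_\square\omega_\square\Big(1+k_\square+|\log\omega_\square|\big(1+\sqrt{k_\square}\big)\Big)\le C\big(\cK+m^2\ell^2|\Gamma|\big).
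\]
Thus $T\sS_\rho(\zeta^2)$ is negligible.
\end{proof}

\subsection{The probability of a skeleton}
Let $\rho_*$ be the Gibbs state of $H_0$. It induces a probability measure $\mathbb P$ on configurations, and hence on skeletons. By Lemma~\ref{lem:skeleton}(ii) we can choose $\kappa=\kappa(m)$ such that the sum of $\e^{-\kappa|\Gamma|}$ over all skeletons with $\Gamma\ne\emptyset$ is at most $1/m$.

\begin{prop}\label{prop:peierls}
Every skeleton $\eta$ with $\Gamma\neq\emptyset$ satisfies $\mathbb P(\eta)<\e^{-\kappa|\Gamma|}$.
\end{prop}
\begin{proof}
Suppose that $\mathbb P(\eta)\ge\e^{-\kappa|\Gamma|}$. Let $\mathsf M=\sum_{B\notin\Gamma}\sum_{b\in B}(1-\eta_Bs_b)$ and
\[
\Phi=\sum_{B\in\Gamma}\Big(\tfrac14-\min_\sigma\mathsf d^\sigma_B\Big)_++\sum_{B\in\partial\Gamma}\Big(\mathsf d_B^{\eta_B}-\tfrac14\Big)_++\frac{|\Gamma|}{\sN}\big(\mathsf M-3\sN\big)_+ .
\]
On configurations with skeleton $\eta$, Lemma~\ref{lem:skeleton}(i) gives $\mathsf M\le\frac14\sN+2\sN$ and $\Phi=0$. Define
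\[
G=\e^{-50\kappa\Phi},\qquad\mathsf z=\Tr\rho_*G^2\ge\e^{-\kappa|\Gamma|},\qquad\rho=G\rho_*G/\mathsf z .
\]
Expectations now refer to $\rho$. Since $\av{\e^{100\kappa\Phi}}=1/\mathsf z$, Jensen's inequality gives
\begin{equation}\label{Phi}
\av\Phi\le|\Gamma|/100 .
\end{equation}

\smallskip\noindent\emph{Upper bound.} The state $\hat\rho=\rho_*^{1/2}G^2\rho_*^{1/2}/\mathsf z$ has the same nonzero spectrum as $\rho$, and $\hat\rho\le\rho_*/\mathsf z$. By operator monotonicity of the logarithm, its entropy relative to $\rho_*$ is at most $\log(1/\mathsf z)$. Thus $F_0(\hat\rho)\le\min F_0+T\kappa|\Gamma|$. If $H_0\Psi=\mathsf E\Psi$, the IMS formula gives
\[
\langle G\Psi,H_0G\Psi\rangle\le\mathsf E\|G\Psi\|^2+C\sum_j\||\nabla_jG|\Psi\|^2 .
\]
Summing over the eigenvectors of $\rho_*$, we obtain
\[
F_0(\rho)-\min F_0\le T\kappa|\Gamma|+C_m\Big\langle\sum_j|\nabla_j\Phi|^2\Big\rangle .
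\]
Each electron affects at most four block spins, and $|\nabla_js_b|\le C\ell^{-3}$. If $N_\Gamma$ counts the electrons in $\{\varrho\le3m\ell\}$, then
\[
\sum_j|\nabla_j\Phi|^2\le C\ell^{-6}\big(N_\Gamma+|\Gamma|^2\sN^{-2}N\big).
\]
Since $\av N\le2L^2+K$, we first get $F_0(\rho)-\min F_0\le C_m\lambda^3(L^2+K)$. Lemma~\ref{lem:apriori} then shows that $K\le C\lambda^2L^2$. Using this and $\av{N_\Gamma}\le C(m^2\ell^2|\Gamma|+\cK)$, we conclude that
\begin{equation}\label{upper}
F_0(\rho)-\min F_0\le\cN .
\end{equation}

\smallskip\noindent\emph{The domains are nearly pure.} By \eqref{Phi}, $\av{\mathsf M}\le4\sN$. A node whose function $\varphi_b$ does not vanish on $U_\sigma$ lies in $\Lambda_\sigma$. Summing \eqref{block1} over these nodes gives
\[
K+\sum_\sigma\int_{U_\sigma}d_\sigma\le\big(4m^{-2}+C\lambda^{1/2}\big)L^2\le\delta L^2 .
\]
Hence Proposition~\ref{prop:cut} applies for every $t$.

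\smallskip\noindent\emph{The wall is expensive.} For $s,s'\in[-1,1]$ we have $2-|s+s'|\le2(1-ss')$. Therefore
\[
\min\Big\{\tfrac14,\ \min_\sigma\mathsf d_B^\sigma\Big\}\le2\sum_{b\sim b'\text{ in }B^*}(1-s_bs_{b'}),
\]
where the sum runs over neighbouring nodes. Indeed, if the right side is below $\frac14$, all the $s_b$ have a common sign $\sigma$, and then the right side dominates $\mathsf d^\sigma_B$. Sum over $B\in\Gamma$. By \eqref{Phi}, the left side has expectation at least $|\Gamma|/5$. On the right we use \eqref{block2}, noting that $I_b\subset Z$ and that $m^2\e^{-cr^2}$ is small. With \eqref{negl}, this gives
\begin{equation}\label{gain}
\lambda\int_Z\av{E^2}\ge c\,m^{-1/8}\lambda\ell|\Gamma|-\cN .
\end{equation}

\smallskip\noindent\emph{The cut is cheap.} The strip $Y_\sigma$ lies in $\Lambda_\sigma\cap\{|\varrho-t|\le3r+1\}$, and hence in $\Lambda_\sigma\cap\{m\ell<\varrho<2m\ell\}$. The latter set is covered by the squares $B^*$ with $B\in\partial\Gamma$ and $\eta_B=\sigma$. Averaging over $t$, we find a value for which
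\[
\sum_\sigma\int_{Y_\sigma}d_\sigma\le\frac{Cr}{m\ell}\sum_{B\in\partial\Gamma}\sum_{b\in B^*}\int\varphi_b\,d_{\eta_B}.
\]
By \eqref{Phi}, $\sum_{B\in\partial\Gamma}\av{\mathsf d_B^{\eta_B}}\le3|\Gamma|$. So \eqref{block1} and \eqref{negl} give $\lambda\cC\le Cm^{-3/8}\lambda\ell|\Gamma|+\cN$.

\smallskip Inserting this bound, \eqref{upper} and \eqref{gain} in Proposition~\ref{prop:cut}, we arrive at
\[
c\cK+\big(cm^{-1/8}-Cm^{-3/8}\big)\lambda\ell|\Gamma|\le C_m\lambda^{1/4}\big(\cK+\lambda\ell|\Gamma|\big).
\]
This is false if $m$ is large and then $\lambda$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bound on $\av N$ was proved after Lemma~\ref{lem:apriori}. By Proposition~\ref{prop:peierls}, with probability at least $1-1/m$ the skeleton is a constant $\sigma=\pm$. In that case Lemma~\ref{lem:skeleton}(i) shows that the average of $1-\sigma s_b$ over all nodes lies in $[0,3/m^2]$. On the other hand, $M/L^2$ is the average of the $\hat s_b$. By Lemmas~\ref{lem:overfill} and \ref{lem:apriori}, the average of $|s_b-\hat s_b|$ has expectation at most $C\lambda^{1/2}$ in $\rho_*$. Markov's inequality concludes the proof, for $m$ large and $\lambda$ small depending on $\varepsilon$.
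\end{proof}

\section{Additional proofs}\label{sec:add}

\subsection{The proof of Lemma~\ref{lem:entropy}}
Let $A_1,A_2,A_3\ge0$ have sum at most $1$, and localize with $X=A_1^{1/2}\oplus A_2^{1/2}\oplus A_3^{1/2}$. The state is even, so its marginals on consecutive factors of the Fock space have entropies $\sS(A_2)$, $\sS(A_1+A_2)$ and so on. Strong subadditivity \cite{LR} therefore reads, as in \cite{HLS},
\[
\sS(A_1+A_2+A_3)+\sS(A_2)\le\sS(A_1+A_2)+\sS(A_2+A_3).
\]
Taking $A_2=0$ gives (i).

For (iii), note that $\mathsf H(U)=\sS(\sum_{\square\subset U}j^2_\square)$ is submodular and translation invariant. Order the cells, and let $\mathsf h_\square$ be the increment of $\mathsf H$ when $\square$ is added to all its predecessors. Then $\mathsf H(U)\ge\sum_{\square\subset U}\mathsf h_\square$ and $\sum_\square\mathsf h_\square=S(\rho)$. Now average over the translates of $U$.

For (ii), suppose first that $A'=A+B$ with $B\ge0$. Subadditivity and the Araki--Lieb inequality \cite{AL} give $|\sS(A')-\sS(A)|\le\sS(B)$. Quasi-free states maximize the entropy at a given one-particle density matrix, and the binary entropy of $x$ is at most $2\sqrt x$. Hence $\sS(B)\le2\sch B$.

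In general, let $B=|A-A'|$ and $R=A+(A-A')_-=A'+(A-A')_+\le1+B$. For $V\geq0$ put
\[
\mathcal P(V)=V^{1/2}(1+V^{1/2}BV^{1/2})^{-1}V^{1/2},
\]
which equals $(V^{-1}+B)^{-1}$ for invertible $V$. The map $\mathcal P$ is monotone, $0\le V-\mathcal P(V)\le VBV$, and $\mathcal P(1+B)\le1$. Therefore all operators in the chain
\[
A\ \ge\ \mathcal P(A)\ \le\ \mathcal P(R)\ \ge\ \mathcal P(A')\ \le\ A'
\]
lie between $0$ and $1$. Each consecutive difference is bounded by $B+ABA$ or by $B+A'BA'$. Applying the first case four times proves (ii). \qed

\subsection{The proof of Lemma~\ref{lem:kin}}
After a gauge transformation, the vector potential on a cell is bounded uniformly. The $j$-th Neumann eigenvalue of $D^2+1$ on the cell is thus at least $cj$, and $n$ fermions in the cell have energy at least $cn^2$. Applied to $\rho_Q$, this gives $\av{N_\square^2}_{\rho_Q}\le Ck_\square$, where $N_\square$ counts the particles in $\square$. This proves (i).

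For (ii), expand $\psi=p+u$ and anticommute the bounded factors $p$ to the left. Then use (i), the bound $\int_\square q\le k_\square$ and the Cauchy--Schwarz inequality.

For (iii), let $f=Qf$. Schur's test gives $\|\Pi\zeta f\|=\|[\Pi,\zeta]f\|\le Cc_0\|\zeta f\|$. Since $D^2\ge6\pi Q$, we have $\|D\zeta f\|^2\ge6\pi(1-Cc_0^2)\|\zeta f\|^2$. For small $c_0$ this implies $\|\zeta Df\|^2\ge4\pi\|\zeta f\|^2$, and so
\[
\|\zeta Df\|^2-2\pi\|\zeta f\|^2\ge\tfrac14\big(\|\zeta Df\|^2+\|\zeta f\|^2\big).
\]
Sum this over the eigenvectors of $Q\gamma Q$, weighted by the eigenvalues. \qed

\subsection{The proof of Lemma~\ref{lem:overfill}}
Fix a valley. The function $\varphi_{b'}$ is an average of indicator functions of squares $J\subset I_b$ of side $\ell$. By convexity, it suffices to show that $\|(N_J-\ell^2)_+\|_\rho^2\le C(\ell^4\mathsf k_b+\ell^2)$, where $N_J=\dG(1_J)$.

Let $A=1_JQ1_J$. Since $\dG(1_J\Pi1_J)\le\Tr1_J\Pi=\ell^2$, we have $N_J-\ell^2\le\dG(A)$. The two sides commute, so $(N_J-\ell^2)_+^2\le\dG(A)^2$. Next,
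\[
A\le A':=2Q1_JQ+2R,\qquad R=\Pi1_JQ1_J\Pi,\qquad\Tr R=\iint_{J\times J^c}|\Pi(x,y)|^2\le C\ell .
\]
From $A^2\le A$ and $A\otimes A\le A'\otimes A'$ we get $\dG(A)^2\le\dG(A')+\dG(A')^2$. Finally, $\|\dG(R)\|\le C\ell$, and Lemma~\ref{lem:kin}(i) gives
\[
\av{\dG(Q1_JQ)^2}\le\int_Jq+\iint_{J\times J}\|u(x)u(y)\|_\rho^2\le C\ell^4\mathsf k_b .\eqno\qed
\]

\subsection{The proof of Lemma~\ref{lem:skeleton}}
A contour of size $j\le\sN^{1/4}$ does not wind around the torus, and we regard it as a subset of $\Z^2$. Its \emph{hull} is its union with the finite components of its complement, and has at most $j^2$ elements. For our adjacency, the outer boundary of a finite connected subset of $\Z^2$ is connected \cite{Timar}. By admissibility, this boundary carries a single sign.

To \emph{erase} the contour, we give that sign to the whole hull. The new labelling is admissible. Its contours are the old ones outside the hull, and the labels adjacent to them are unchanged.

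Let $n_j$ be the current number of contours of size $j$. As long as some $j$ satisfies
\[
0<n_j<\frac{\sN}{2m^2j^4},
\]
take the smallest such $j$ and erase all contours of that size, in a fixed order. Such a $j$ is smaller than $\sN^{1/4}$. No contour is ever created, so each $j$ is used at most once. The number of relabelled plaquettes is thus at most $\sum_j\sN/(2m^2j^2)\le\sN/m^2$. The final labelling is the skeleton, and (i) holds.

A skeleton with $\Gamma\ne\emptyset$ is determined by its contours and the signs adjacent to them. There are at most $\sN C^j$ such signed contours of size $j$. In a skeleton, each $n_j$ is either zero or at least $\sN/(2m^2j^4)$. The number of skeletons with prescribed $(n_j)$ is therefore at most
\[
\prod_j\frac{(\sN C^j)^{n_j}}{n_j!}\le\prod_j\big(2\e\,m^2j^4C^j\big)^{n_j}\le(C'm^2)^{|\Gamma|}.
\]
There are at most $2^n$ sequences with $\sum_jjn_j=n$, which proves (ii). \qed

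\end{document}
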